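\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
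\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On Dade's conjecture in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dade's conjecture predicts the number of irreducible characters of each
defect in a block of a finite group. We prove its ordinary form for all
blocks of the finite simply connected groups of Lie type in the defining
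characteristic $p$, provided that $p>3(h-1)$, where $h$ is the Coxeter
number. In particular, it holds for $F_4(q)$, $E_6(q)$, ${}^2E_6(q)$,
$E_7(q)$ and $E_8(q)$ when $p\geq 89$. The main tool is an exact formula,
uniform in the type, which computes the alternating sum of the character
degrees of the parabolic subgroups from the character degrees of reductive
subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. The defect of an irreducible character $\chi$ of a finite
group $G$ is the integer $d$ with $p^d\chi(1)_p=|G|_p$. Suppose that
$O_p(G)=1$ and that $B$ is a $p$-block of positive defect. Dade's ordinary
conjecture \cite{Dade} states that
\[
\sum_{C}(-1)^{|C|}\,k_d(N_G(C),B)=0\qquad\text{for all }d.
\]
Here $C$ runs over the classes of chains of non-trivial $p$-subgroups, and
$k_d(N_G(C),B)$ counts the characters of defect $d$ in the blocks inducing to
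$B$.

The characters of largest defect are the subject of the McKay conjecture.
For groups of Lie type in the defining characteristic, the inductive McKay
condition was verified by Brunat and Himstedt \cite{BH} in types $B$, $C$ and
$E_7$ at good primes, and by Sp\"ath \cite{S12} in general. The McKay
conjecture is now a theorem of Cabanes and Sp\"ath \cite{CS26}. Dade's
conjecture has also been reduced to a condition on simple groups \cite{S17}.

Much less is known about the other defects in the defining characteristic.
The ordinary conjecture was proved for general linear groups by Olsson and Uno
\cite{OU}, and for further groups of type $A$ by Sukizaki \cite{Suk}, Ku
\cite{Ku} and Bird \cite{Bird}. Several families of small rank have been
treated by computing the characters of all parabolic subgroups; see for
instance \cite{AHH}. To our knowledge the conjecture is open for the families
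$F_4$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$. We prove it in all types when $p$ is
not small.

\begin{theorem}\label{main}
Let $\bG$ be a simple simply connected algebraic group over $\F_q$, with
Frobenius map $F$ and Coxeter number $h$. If the characteristic $p$ satisfies
$p>3(h-1)$, then Dade's ordinary conjecture holds for every $p$-block of
$\bG^F$.
\end{theorem}

The chains may be replaced by parabolic subgroups. Three problems then have
to be dealt with.

The first is that no parametrization of the characters of these subgroups is
available in general. Theorem~\ref{formula} makes one unnecessary. It is an
identity between the complete lists of character degrees of the Levi subgroups
and of the parabolic subgroups of the reductive centralizers $R_e$ of
nilpotent elements. The term $e=0$ is the sum in Dade's conjecture. We prove
the identity by counting representations of surface groups. In genus one this
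is the count of commuting pairs used by Kn\"orr and Robinson \cite{KR}. In
higher genus it leads to the null cone of a moment map. The duality we need
there is modelled on the one found for quivers by Bozec, Schiffmann and
Vasserot \cite{BSV}. Its proof adapts the integral identity and the
dimensional reduction of Donaldson--Thomas theory \cite{KS,Dav}.

The second problem is that the groups $R_e$ are disconnected. The induction
therefore requires control of automorphisms and of cohomological
obstructions, just as in the inductive McKay condition. Here we rely on
\cite{S12,CS13,CS17,S25}.

The last problem is to prove the identity that remains
(Theorem~\ref{count}). It compares the characters of a reductive group with
data attached to its nilpotent orbits. We deduce it from Lusztig's
classification, using generating functions in the classical types and a
Lefschetz formula in the exceptional types.

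\begin{corollary}\label{cor}
Let $q$ be a power of $p$. Dade's ordinary conjecture holds for all $p$-blocks
of the following simple groups and of their covering groups:
\begin{itemize}
\item[(a)] $F_4(q)$, $E_6(q)$ and ${}^2E_6(q)$ if $p\geq37$,
\item[(b)] $E_7(q)$ if $p\geq53$,
\item[(c)] $E_8(q)$ if $p\geq89$.
\end{itemize}
\end{corollary}

Section~\ref{setup} fixes the notation, and Section~\ref{secformula} proves
the formula for parabolic subgroups. In Section~\ref{reduction} we state the
remaining identity and reduce it to simple groups. Section~\ref{lefschetz}
expresses one side of it through Lefschetz numbers. Sections~\ref{classical}
and~\ref{exceptional} treat the classical and the exceptional groups, and
Section~\ref{proof} concludes the proof.

\section{Notation and setup}\label{setup}

\subsection{Reductive groups}
Algebraic groups are defined over $\F_q$ and written in bold, and $H=\bH^F$.
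Reductive groups need not be connected. Sums over a variety, and its
cardinality, refer to rational points. We put
$\varepsilon_H=(-1)^{r}$, where $r$ is the $\F_q$-rank of $\bH$.

\begin{hypothesis}\label{hyp}
The group $\bH$ is reductive, $p\geq5$ does not divide $|\bH/\bH^\circ|$, and
$p>3(h-1)$ for the Coxeter number $h$ of each simple factor of $\bH^\circ$.
\end{hypothesis}

Assume this, and let $\fh$ be the Lie algebra. Then the Jacobson--Morozov
theory applies \cite[Chapter 5]{Car}. A nilpotent $e\in\fh$ lies in an
$\mathfrak{sl}_2$-triple, which integrates to $\SL_2$ and has weights at most
$2h-2$. The triples through $e$ are parametrized by their middle terms. These
form an affine subspace of $\fh$, on which $R_u(C_{\bH}(e))$ acts simply
transitively. We write $\cO_e$ for the orbit of $e$ and $\bR_e$ for the
centralizer in $\bH$ of a triple. Its root datum and component group are as in
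characteristic zero \cite{McN}. For exceptional groups they are tabulated in
\cite{Al,LT}. The group $\bR_e$ again satisfies Hypothesis~\ref{hyp}.

\subsection{Euler integrals}
Let $\bH$ be any reductive group. By a \emph{cocharacter} we mean a real
cocharacter of an $\F_q$-split torus. A cocharacter $x$ splits each module as
$M=M_-\oplus M_0\oplus M_+$, and we put $M_{\geq0}=M_0\oplus M_+$. It also
defines a parabolic subgroup $P_x=L_xU_x$, with $L_x=C_H(x)$. Identifying $x$
with its $U_x$-conjugates gives the vector building $\cB(H)$, in which $x$ has
stabilizer $P_x$.

Let $\chi_c$ be the Euler characteristic with compact support, so that an open
$j$-cell has measure $(-1)^j$. For an invariant constructible function
$\varphi$ put
\[
\int_H\varphi=\int_{\cB(H)/H}\varphi\,d\chi_c
=\frac1{|H|}\int_{\cB(H)}|P_x|\,\varphi(x)\,d\chi_c .
\]
For connected $\bH$, the integral of a function of $P_x$ is, up to sign, the
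usual alternating sum over the standard parabolic subgroups. By the
Solomon--Tits theorem,
$\St(H):=\chi_c(\cB(H))=\varepsilon_H|H^\circ|_p$.

Let $\bH$ act on an affine variety, and let $a$ be a rational point. Write
$\cB_a$ for the set of $x\in\cB(H)$ for which the limit $a_x$ of $a$ along $x$
exists. Write $\cB_a^\circ$ for the subset where $\bH a_x$ is closed. This
condition is equivalent to $\bL_xa_x$ being closed \cite{Ri}.

\begin{lemma}\label{cone}
\begin{itemize}
\item[(a)] If $\bH a$ is closed, then $\cB_a=\cB(C_H(a))$. Otherwise
$\chi_c(\cB_a)=0$.
\item[(b)] The points $a_x$ with $x\in\cB_a^\circ$ lie in one $H$-orbit, and
\[
\int_{\cB_a^\circ}\St(C_{L_x}(a_x))\,d\chi_c=1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
On each apartment, $\cB_a$ is defined by weak linear inequalities and
$\cB_a^\circ$ by further strict ones. Moreover $\cB_a^\circ\neq\emptyset$; see
\cite{Ke}. So both sets are convex.

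If $\bH a$ is closed and $x\in\cB_a$, then $a_x\in U_xa$ by
\cite[Theorems 3.1, 3.3]{BMRT}. Thus a representative of $x$ fixes $a$. If
$\bH a$ is not closed, take $x\in\cB_a^\circ$. No point of $\cB_a$ is opposite
to $x$, as otherwise a representative of $x$ would fix $a$. So the unit sphere
of $\cB_a$ is contractible, and $\chi_c(\cB_a)=0$.

Let $x\in\cB_a^\circ$. The points near $x$ are the $x+y$ with $y\in\cB(L_x)$
small, and $a_{x+y}=(a_x)_y$. By (a), the $H$-orbit of $a_x$ is locally
constant, and the tangent cone of $\cB_a^\circ$ at $x$ is
$\cB(C_{L_x}(a_x))$. The integrand in (b) is therefore the stalkwise Euler
characteristic of the dualizing complex of $\cB_a^\circ$. Its integral is the
ordinary Euler characteristic, which is $1$.
\end{proof}

\subsection{Semisimple tuples}
Assume Hypothesis~\ref{hyp}. We call a tuple $\rho$ of elements of $H$
\emph{semisimple} if the group $\Gamma$ it generates acts semisimply on $\fh$.
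In this case $\Gamma$ has a fixed point on every stable affine subspace of
$\fh$.

\begin{lemma}\label{cr}
\begin{itemize}
\item[(a)] A tuple in $R_e$ (where $e=0$ is allowed) has a closed
$\bR_e$-orbit if and only if it is semisimple.
\item[(b)] If $\rho$ is semisimple, then $\bZ=C_{\bH}(\Gamma)$ is reductive
with Lie algebra $\fz=\fh^\Gamma$. Stabilizers in $\bZ$ of tuples of elements
of $\fh$ are smooth. A nilpotent $e\in\fz$ lies in exactly
$|R_u(C_Z(e))|$ triples in $\fz$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $\bR=\bR_e$. The orbit is closed if and only if $\Gamma$ is completely
reducible in $\bR$, and then so is its normal subgroup $\Gamma\cap\bR^\circ$
\cite{BMR}. By \cite[Th\'eor\`eme 5.4]{Se}, the latter then acts semisimply on
every module on which the sum of the positive coroots of $\bR$ has weights
less than $p$. This applies to $\fh$. Indeed, the $\SL_2$ attached to $e$ acts
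semisimply on $\fh$, so it fixes a triple through a regular nilpotent element
of $\operatorname{Lie}\bR$. The sum in question is conjugate to the
cocharacter of that triple. As $\Gamma\cap\bR^\circ$ has $p'$-index in
$\Gamma$, the tuple is semisimple.

Conversely, let $\rho$ be semisimple and contained in a parabolic subgroup
$P_x$ of $R$. Let $\xi$ be the element of the derived Lie algebra on which the
simple roots take the value $0$ or $1$ according as they belong to $\bL_x$ or
not. Then $\Gamma$ fixes a point of $\xi+\fu_x=U_x\cdot\xi$. So it is
$U_x$-conjugate to a subgroup of $L_x$.

(b) Centralizers of closed subgroup schemes of $\bH^\circ$ are smooth
\cite{He}, and smoothness is preserved on taking fixed points under the
$p'$-group $\Gamma/(\Gamma\cap\bH^\circ)$. The group $\bZ$ is reductive as the
orbit of $\rho$ is closed. Finally, $\Gamma$ fixes a triple through $e$, and
the fixed triples form a torsor under $R_u(C_{\bH}(e))^\Gamma$.
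\end{proof}

\section{Character degrees of parabolic subgroups}\label{secformula}

For a finite group $K$, a central element $z$ and $s\in\C$, put
\[
\zeta_z(K)=\sum_{\chi\in\Irr(K)}\frac{\chi(z)}{\chi(1)}
\Bigl(\frac{|K|}{\chi(1)}\Bigr)^{s}.
\]

\begin{theorem}\label{formula}
Assume Hypothesis~\ref{hyp}, and let $z\in Z(\bH)^F$. Then
\[
\int_H|U_x|^s\,\zeta_z(L_x)
=\sum_e q^{\frac s2\dim\cO_e}\int_{R_e}\zeta_z(P_y),
\]
where $e$ runs over the $H$-classes of nilpotent elements, and $P_y$ is taken
in $R_e$.
\end{theorem}

Both sides are linear combinations of functions $n^s$ with $n$ a positive
integer. So it is enough to take $s=2g-2$ with $g\geq1$. By Frobenius'
formula, $|K|\zeta_z(K)$ is then the number of tuples in $K^{2g}$ with
$\prod_i[a_i,b_i]=z$. We call such tuples \emph{solutions}.

Fix a semisimple solution $\rho$ in $H$, with $\Gamma$, $\bZ$ and $\fz$ as in
Lemma~\ref{cr}. Put
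\[
M=\fz^2\oplus\fh^{2g-2},\qquad
\mu(X_1,Y_1,\dots,X_g,Y_g)=\operatorname{pr}\sum_i[X_i,Y_i],
\]
where $\operatorname{pr}:\fh\to\fz$ is the $\Gamma$-equivariant projection.
Call $m\in M$ \emph{null} if $0$ lies in the closure of $\bZ m$. For a
cocharacter $x$ of $\bZ$, put $Z_x=C_Z(x)$, and let $n(x)$ be the number of
null $m\in M_0$ with $\mu(m)=0$. For $m\in M_0$, being null for $\bZ$ and for
$\bZ_x$ are equivalent \cite{Ri}.

\subsection{Linearization}

\begin{proposition}\label{linear}
The number of solutions in $H$ having a limit that is $H$-conjugate to $\rho$
equals $n(0)\,|H|/|Z|$.
\end{proposition}

\begin{proof}
Let $x$ be a cocharacter of $\bZ$, and let $U=U_x\subseteq H$ have Lie algebra
$\fu$. Let $|U|\,l(x)$ be the number of solutions in $P_x$ with limit $\rho$.
Let $|\fz_+|\,l'(x)$ be the number of $m\in M_+$ with $\mu(m)=0$. Insert
Lemma~\ref{cone}(b) for each solution, and for each null vector, and
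interchange sum and integral. The number in the statement becomes
$|H|\int_Z\St(Z_x)\,l(x)/|Z_x|$, and $n(0)$ becomes
$|Z|\int_Z\St(Z_x)\,l'(x)/|Z_x|$. So we must show that $l(x)=l'(x)$.

As $U$ has class less than $p$, the orbit method applies \cite{Kaz}. The
characters $\theta_f\in\Irr(U)$ are indexed by the coadjoint orbits, and
$\theta_f(1)^2=q^{\rk(f,\fu)}$, where $\rk(f,\fu)$ is the rank of the form
$f([\ ,\ ])$ on $\fu$. We need two facts.

First, the $\Gamma$-fixed points of a $\Gamma$-stable orbit form exactly one
$U^\Gamma$-orbit. We argue along the lower central series $(\fu_i)$. Take a
$\Gamma$-fixed linear form on $\fu_{i+1}$, with stabilizer $\mathfrak s$. Then
$\exp\mathfrak s$ acts on its extensions to $\fu_i$ by translations, through a
linear map defined on $\mathfrak s$. By semisimplicity, each stable orbit has a
fixed point, which is unique up to $\exp\mathfrak s^\Gamma$.

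Second, if $f$ is $\Gamma$-fixed, then $\theta_f$ extends to
$U\rtimes\Gamma/\langle z\rangle$. Suppose that some $\Gamma$-stable ideal
$\mathfrak a$ is isotropic and not contained in the radical of $f([\ ,\ ])$.
Then $\theta_f$ is induced from the corresponding character of
$\exp\mathfrak a^\perp$, and we use induction. Otherwise $\theta_f$ factors
through a Heisenberg group, and the Weil representation \cite{Ge} gives an
extension.

Now $|U|\,l(x)$ is the coefficient of $1$ in
$\prod_i\sum_{u,u'\in U}[ua_i,u'b_i]$, computed modulo $z$. By Schur's lemma,
the $i$th factor kills the idempotent of $\theta\in\Irr(U)$ unless $a_i$ and
$b_i$ fix $\theta$. On an extension of $\theta$ it acts by
$(|U|/\theta(1))^2$. (This is a case of a formula of Turaev \cite{Tu}.) Hence
\[
l(x)=\sum_{\theta\in\Irr(U)^\Gamma}\Bigl(\frac{|U|}{\theta(1)}\Bigr)^{2g-2}
=\sum_{f\in\fz_+^*}q^{(g-1)(2\dim\fu-\rk(f,\fu))-\rk(f,\fz_+)} .
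\]
Fourier inversion on $\fz_+$ gives the same expression for $l'(x)$.
\end{proof}

\subsection{The null cone}
We shall evaluate point counts at $F^{-1}$. Suppose that a quantity $N$,
computed with $F^n$ in place of $F$, has the form $\sum c_i\lambda_i^n$ for all
$n>0$ congruent to $-1$ modulo some integer. We then put
$N^\vee=\sum c_i\lambda_i^{-1}$, and similarly for quotients of such sums.

Let $Q$ be a polynomial on a vector space $A$, and let $j$ be the inclusion of
$\{Q\neq0\}$. Let $J$ be the trace function of
$Rj_*\overline{\mathbb Q}_\ell$. Define
\[
K(a)=0\ \text{ if }Q(a)\neq0,\qquad K(a)=1-\frac{J(a)}{1-q}\ \text{ if }Q(a)=0.
\]
This function stands in for the vanishing cycles of $Q$. It is zero wherever
$dQ\neq0$, because $J=1-q$ at the smooth points of the divisor.

\begin{lemma}\label{braden}
Let $\mathbb G_m$ act linearly on $A=A_-\oplus A_0\oplus A_+$, with $Q$
semi-invariant. Let $a_0\in A_0$, and put
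$\Theta=\sum_{a\in A_+}K(a_0+a)$.
\begin{itemize}
\item[(a)] If $Q$ is invariant, then $\Theta=|A_+|K_0(a_0)$, where $K_0$ is
attached to $Q|_{A_0}$.
\item[(b)] If $A_-=0$ and $Q$ is linear in $A_+$, then $\Theta=|A_+|$ when $Q$
vanishes on $a_0+A_+$, and $\Theta=0$ otherwise.
\item[(c)] If $A_0=0$ and $Q$ vanishes on $A_+$, then
$\Theta=|A|\,\Psi^\vee$. Here $\Psi$ is the average of
$\sum_{a\in A_-}\psi(Q(a))$ over the non-trivial additive characters $\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $i_\pm$ be the inclusion of $A_0\oplus A_\pm$ and $\pi_\pm$ its projection
to $A_0$. Braden's theorem \cite{Bra} says that
$\pi_{+!}\,i_+^*\cong\pi_{-*}\,i_-^!$ on equivariant complexes. By base change
and purity, $\sum_{a\in A_+}J(a_0+a)$ is thus $|A_+|$ times the trace at $a_0$
of the direct image in $A_0$ of the constant sheaf on
$\{Q\neq0\}\cap(A_0\oplus A_-)$.

In (a) this set is the preimage of $\{Q\neq0\}\cap A_0$, so the trace is
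$J_0(a_0)$. In (b) the set is empty. In (c), if it has $N$ points, the trace is
$|A_-|N^\vee$ by Poincar\'e duality, while $\Psi=|A_-|-qN/(q-1)$. In each case
the claim follows from the definition of $K$.
\end{proof}

\begin{proposition}\label{null}
We have
\[
\int_{\cB(Z)}\frac{|M_+|}{|\fz_+|}\,n(x)\,d\chi_c
=\sum_{e\in\fz\ \mathrm{nilpotent}}q^{(g-1)\dim\cO_e}\,
\varepsilon_{C_Z(e)}\,|C_Z^\circ(e)|_p .
\]
\end{proposition}

\begin{proof}
The Killing form is non-degenerate on $[\fh,\fh]^\Gamma$. Extend it to a
non-degenerate $\bZ^\circ$-invariant form on $\fz$. From now on replace $\bZ$
by $\bZ^\circ$. Put $A=M\oplus\fz$ and $Q(m,f)=\langle f,\mu(m)\rangle$.

Apply Lemma~\ref{braden}(b) on $M_0\oplus\fz_0$ to the scaling of $f$, and
then Lemma~\ref{braden}(a) to $x$. The integrand becomes
$|\fz|^{-1}\sum K(m,f)$, summed over the $(m,f)\in A_{\geq0}$ with $m$ null.
So the left side is
\[
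I=|\fz|^{-1}\sum_{m\ \mathrm{null},\ f}K(m,f)\,\chi_c(\cB_{(m,f)}).
\]
Suppose that $m\neq0$ and $K(m,f)\neq0$. Then $dQ=0$, so $f\cdot m=0$. By
Lemma~\ref{cr}(b), $f$ lies in the Lie algebra of the stabilizer of $m$. This
stabilizer is contained in Kempf's optimal parabolic subgroup for $m$
\cite{Ke}. Hence $(m,f)$ has a limit of the form $(0,f')$, and
$\chi_c(\cB_{(m,f)})=0$ by Lemma~\ref{cone}(a). Only $m=0$ remains, so
\[
I=|\fz|^{-1}\int_{\cB(Z)}\ \sum_{f\in\fz_{\geq0}}K(0,f)\,d\chi_c .
\]
Combining $x$ with the scalings of $m$ and $f$, we obtain an action of
$\mathbb G_m$ with positive part $\fz_{\geq0}$ and negative part
$M\oplus\fz_-$. Moreover $\sum_m\psi(Q(m,f))=|M|q^{-r(f)}$, where
$r(f)=\rk(\ad f|_\fz)+(g-1)\rk(\ad f|_\fh)$. Use Lemma~\ref{braden}(c) and
replace $x$ by $-x$. This gives the first equality in
\[
I=\int_{\cB(Z)}\Bigl(\sum_{f\in\fz_+}q^{-r(f)}\Bigr)^{\!\vee}d\chi_c
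=\Bigl(\int_{\cB(Z)}\sum_{f\in\fz_+}\frac{q^{-r(f)}}{|\fz_+|}\,d\chi_c
\Bigr)^{\!\vee}
=\Bigl(\sum_{e}\frac{q^{-r(e)}}{\St(Z)}\Bigr)^{\!\vee}.
\]
The second holds because the orbit of $x$ in $\cB(Z)$ is a flag variety, whose
number of points satisfies $N^\vee=N/|\fz_+|$. The third is
Lemma~\ref{cone}(b) for the nilpotent elements $e\in\fz$, since
$\St(Z_x)=\St(Z)/|\fz_+|$.

By Lang's theorem, the number of points in the $\bZ$-orbit of $e$ is the
average of $|Z|/|C|$, where $\bC$ runs over the twists of $C_{\bZ}^\circ(e)$ by
the elements of the component group. The order formula gives
$|C|^\vee=\varepsilon_C\,q^{-\dim\bC}|C|/|C|_p$ for every connected group
$\bC$. Substituting this for $\bC$ and $\bZ$, and using
$r(e)=\dim\bZ-\dim\bC+(g-1)\dim\cO_e$, we obtain the right side.
\end{proof}

\subsection{Proof of Theorem~\ref{formula}}
We sort both sides by the $H$-class of a semisimple solution $\rho$.

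On the left, attach to each solution in $L_x$ its semisimple limit.
Proposition~\ref{linear}, applied to $\bL_x$, shows that $\rho$ contributes
$\int_Z|U_x|^{2g-2}n(x)/|Z_x|$. This is $|Z|^{-1}$ times the left side of
Proposition~\ref{null}.

On the right, $\int_{R_e}\zeta_z(P_y)$ is $|R_e|^{-1}$ times the sum of
$\chi_c(\cB_\rho)$ over all solutions $\rho$ in $R_e$. By
Lemmas~\ref{cone}(a) and~\ref{cr}(a), only the semisimple ones count, each with
weight $\St(C_{R_e}(\rho))$. So the class of $\rho$ contributes $|Z|^{-1}$
times the sum of $\St(R_e\cap Z)$ over all triples in $\fz$. By
Lemma~\ref{cr}(b), this sum is the right side of Proposition~\ref{null}.
\hfill$\square$

\section{Reduction to simple groups}\label{reduction}

\subsection{Two graded sets}
Let $\bH$ satisfy Hypothesis~\ref{hyp}, and write $|H|_p=q^{N(H)}$.
\begin{itemize}
\item $\cG(H)$ is the set of $H$-classes of pairs $(x,\chi)$, where $x$ is a
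cocharacter and $\chi\in\Irr(L_x)$. The degree of the pair is
$\deg\chi=\log_q\chi(1)_p$.
\item $\cL(H)$ is the set of $H$-classes of data $(e,y,\tau)$. Here $e$ is a
nilpotent element with a triple, $y$ is a cocharacter of $Z(\bR_e^\circ)$, and
$\tau\in\Irr(C_{R_e}(y))$ is trivial on all $p$-elements. The degree is
$\deg e=N(H)-\frac12\dim\cO_e$, the dimension of the Springer fibre.
\end{itemize}
Both sets are finite unions of cells. The \emph{count} of a subset
$\mathcal S$ is the polynomial
$[\mathcal S]=\int_{\mathcal S}v^{\deg}\,d\chi_c$. We write $[\mathcal S]_z$
when each element is weighted by the value of its central character at $z$.

An element of either set is an irreducible equivariant vector bundle on an
$H$-orbit. Clifford theory applies to such bundles as it does to characters.

\subsection{Admissible groups}
Let $\bG$ be simple and simply connected. In types $A_1$, $A_2$ and $G_2$,
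every group of automorphisms of $G$ is called \emph{admissible}. In the other
types, an admissible group must consist of algebraic automorphisms, and
moreover:
\begin{itemize}
\item in types $C_n$ ($n\geq3$) and $E_7$, it consists of inner automorphisms;
\item in type $E_6$, its image in $\Out(G)$ has order at most $2$;
\item in type $D_n$ ($n\geq4$), either $G=\Spin(V)$ and it is induced by
elements of $\Or(V)$, or $n=4$ and its image lies in a subgroup of $\Out(G)$ of
order $3$ or $6$.
\end{itemize}
Let $\mathbf S$ be the simply connected cover of the derived group of
$\bH^\circ$. Then $S$ is a direct product of such groups $G$, over extensions
of $\F_q$. We call $\bH$ \emph{admissible} if it satisfies
Hypothesis~\ref{hyp} and the stabilizer in $H$ of each factor induces an
admissible group on it.

\begin{lemma}\label{closed}
If $\bH$ is admissible, so is $\bR_e$.
\end{lemma}

\begin{proof}
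We work in one factor $G$, with $e\neq0$. In type $A$ all factors of $\bR_e$
have type $A$. In a symplectic or orthogonal group the centralizer of a triple
is a product of symplectic and orthogonal groups. In all cases, only factors of
type $A_1$, $A_2$ or $G_2$ are permuted. So only these can acquire field
automorphisms.

For $D_4$ and the exceptional groups, the tables show that factors of type
$C_n$ ($n\geq3$), $D_n$ or $E_n$ occur only when $\bR_e^\circ$ is simply
connected and semisimple. In these cases $\bR_e=\bR_e^\circ Z(\bG)$, apart from
$E_6.2$ and $\Spin_8.S_3$ in $E_8$. The three rational forms of the latter have
images of order $6$, $3$ and $2$ in $\Out$. For the last one, the twisting
element can be chosen to act as a reflection. It is rational for the twisted
form, so it generates the image.
\end{proof}

\begin{theorem}\label{count}
If $\bH$ is admissible and $z\in Z(\bH)^F$, then $[\cG(H)]_z=[\cL(H)]_z$.
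\end{theorem}

\subsection{Clifford theory}
Let $a,b$ be automorphisms of $S$ whose commutator is conjugation by $c\in S$.
If a bundle is fixed by $a$ and $b$, choose intertwiners $T_a,T_b$. Then
$[T_a,T_b]=\kappa\,c$ for a scalar $\kappa$ independent of the choice. Let
$[\cG(S)]_{a,b,c}$ be the count of the fixed elements, weighted by $\kappa$,
and define $[\cL(S)]_{a,b,c}$ in the same way.

\begin{lemma}\label{clifford}
Theorem~\ref{count} follows if
\begin{equation}\label{goal}
[\cG(G)]_{a,b,c}=[\cL(G)]_{a,b,c}
\end{equation}
whenever $\bG$ is simple and simply connected, satisfies
Hypothesis~\ref{hyp}, and $\langle a,b\rangle$ is admissible. If
$\langle a,b\rangle$ has cyclic image in $\Out(G)$, then \eqref{goal} holds as
soon as the two fixed sets have the same count over each $\nu\in\Irr(Z(G))$.
\end{lemma}

\begin{proof}
Write $c\mapsto\bar c$ for the map $S\to H$. Its image has $p'$-index, so
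degrees, and triviality on $p$-elements, can be tested on $S$. The bundles
above a given one correspond to the simple modules of a twisted group algebra.
Counting these by commutators gives
\[
[\cG(H)]_z=\frac1{|H||S|}
\sum_{\substack{a,b\in H,\ c\in S\\ {[a,b]}=z\bar c}}
(-1)^{\dim Y^{a,b}}\,[\cG(S)]_{a,b,c},
\]
where $Y$ is the space of cocharacters of $Z(\bH^\circ)$. The sum over $c$
removes the bundles that are non-trivial on the kernel of $S\to H$. The same
formula holds for $\cL$.

Both $\cG(S)$ and $\cL(S)$ are products over the factors of $S$. So we may
assume that $\langle a,b\rangle$ permutes $k$ factors transitively. The triple
$(a,b,c)$ defines an extension of $\Z^2$ by $S$, and
$\kappa\in H^2(\Z^2,\C^\times)=\C^\times$ is the obstruction to extending the
bundle. A fixed bundle is tensor induced from a bundle for one factor, fixed by
a subgroup of index $k$ in $\Z^2$. Its degree is $k$ times as large. Its
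obstruction is obtained by corestriction, which is the identity of $\C^\times$.
This reduces the claim to one factor.

In the cyclic case, a fixed bundle extends to $G\rtimes\Z$. So $\kappa$ is the
value of its central character at an element that depends only on $(a,b,c)$.
\end{proof}

In the next three sections we prove \eqref{goal}. We write $\cG,\cL$ for
$\cG(G),\cL(G)$, and $\cG_\nu,\cL_\nu$ for the parts over $\nu$.

\section{Semisimple parameters and Lefschetz numbers}\label{lefschetz}

\begin{lemma}\label{lef}
Let $X$ be a coset of a closed subgroup of a compact torus. Let $W_X$ and $K$
be finite groups of affine maps of $X$, with $K$ normalizing $W_X$. Let $\Phi$
be an affine map normalizing $W_X$ and $W_XK$, with linear part $p^j\phi$,
where $j>0$ and $\phi$ has finite order. Consider the $W_X$-orbits of tangent
vectors $(s,x)$ that are fixed by $K$ and by $(\Phi,\phi)$. Their Euler
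characteristic $\chi_c$ is the Lefschetz number $\Lef(\Phi,(X/W_X)^K)$.
\end{lemma}

\begin{proof}
Near a fixed point $s$, the polyhedron $(X/W_X)^K$ is a cone $D$ on which
$\Phi$ acts as $p^j\phi$. Since $\Phi$ is expanding, its index at $s$ is the
trace of $\phi$ on $H_c^*(D)$, that is, $\chi_c(D^\phi)$. And $D^\phi$ is the
set of fixed orbits over $s$.
\end{proof}

Choose a regular embedding $\bG\subseteq\wt{\bG}$ to which the graph and field
automorphisms extend. Define $\wt{\cG}$ and $\wt{\cL}$ as the sets for $\wt G$,
but using only cocharacters of $\bG$. Let $\wt\nu$ extend $\nu$ to $Z(\wt G)$,
with $\wt\nu=1$ if $\nu=1$. Let $T$, $W$ and $C$ be a maximal torus, the Weyl
group and the centre of the compact simply connected group with the dual root
system. Identify $\overline{\F}_p^\times$ with the complex $p'$-roots of unity,
and cocharacters with tangent vectors to $T$.

Consider the $W$-orbits of triples $(s,x,\rho)$, where $(s,x)$ is a tangent
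vector to $T$ and $\rho$ is a unipotent character of the split group whose
roots are those trivial on $s$ and $x$. Lusztig's Jordan decomposition
\cite{L84} identifies $\wt{\cG}_{\wt\nu}$ with the orbits fixed by $\gamma F$.
Here $\gamma\in C$ represents $\nu$ in $C/(F-1)C\cong\Irr(Z(G))$, and the
degree is the $a$-value of $\rho$. We have used that the unipotent characters
of a twisted group correspond, with their $a$-values, to the fixed unipotent
characters of the split group.

This identification is equivariant for graph and field automorphisms
\cite[Theorem 3.1]{CS13}. Translation by $C^F$ corresponds to multiplication by
linear characters. Restriction from $\wt L_x$ to $L_x$ is multiplicity free
\cite{L88}. So below a $C^F$-orbit with stabilizer of order $k$ there are
exactly $k$ elements of $\cG_\nu$, and they form one orbit under diagonal
automorphisms.

\section{Classical groups}\label{classical}

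\subsection{Type $A$}

\begin{proposition}
Equation \eqref{goal} holds for the groups $G=\SL_n^\epsilon(q)$.
\end{proposition}

\begin{proof}
Let $\wt G=\GL_n^\epsilon(q)$ and $\Lambda=\Irr(\wt G/G)$. Let $\cA$ be
generated by the pinned graph automorphism $\sigma$, together with the field
automorphisms if $n\leq3$. We follow the method of \cite{S12,CS17}.

\emph{Step 1. Each $\wt G$-orbit in $\cG$ or $\cL$ contains a bundle $\omega$
that has stabilizer $\wt G_\omega\rtimes\cA_\omega$ and extends to
$G\rtimes\cA_\omega$.}

Let $n\geq4$. We need a $\sigma$-fixed point in each $\sigma$-stable orbit. Let
$x$ be dominant and $\sigma$-fixed. A $\sigma$-stable nilpotent $\wt L_x$-class
splits into an odd number of $L_x$-classes unless all its Jordan blocks are
even. In that case it contains a $\sigma$-fixed element. So it always contains
a $\sigma$-stable $L_x$-class. With $x=0$ this settles $\cL$, where an orbit has
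one member over each $G$-class. By \cite{Kaw}, each $\wt\chi\in\Irr(\wt L_x)$
occurs exactly once in the generalized Gelfand--Graev character of its wave
front set. The corresponding character for a $\sigma$-stable $L_x$-class thus
singles out one constituent of $\wt\chi|_{L_x}$. This settles $\cG$.

Let $n\leq3$. For $x=0$ use \cite[Theorem A]{S25}. For regular $e$ take the
triple given by the pinning. All other orbits are single points. Extendibility
is automatic when $\cA_\omega$ is cyclic. In the remaining cases the character
is linear. Its stabilizer is generated over $L_x$ or $R_e$ by commuting
elements, since $x$ or $e$ can be taken over $\F_p$ and fixed by an element of
$\SL_3(p)\sigma$. Hence the character extends.

\emph{Step 2.} Let $\wt\omega$ lie above $\omega$. Then $\wt G_\omega$ is the
common kernel of the characters in $\Lambda$ fixing $\wt\omega$. The group
$\cA_\omega$ consists of the $\alpha$ with
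${}^\alpha\wt\omega=\lambda_\alpha\wt\omega$ for some
$\lambda_\alpha\in\Lambda$. Multiplying the extensions of $\omega$ to
$\wt G_\omega$ and to $G\rtimes\cA_\omega$ gives a projective action of the
stabilizer. Its factor set is determined by the $\lambda_\alpha$, as in
\cite[Lemma 2.11]{S12}. So the contribution of the orbit to \eqref{goal}
depends only on the degree, the central character and the stabilizer in
$\Lambda\rtimes\cA$ of $\wt\omega$. It now suffices to show that, for each
subgroup of $\Lambda\rtimes\cA$, the fixed sets in $\wt{\cG}$ and $\wt{\cL}$
have the same count over each $\wt\nu$.

\emph{Step 3.} A pair $(s,\rho)$ attaches a partition to each eigenvalue of
$s$. Suppose that these partitions have in all $c_i>0$ columns of length $k_i$,
where $0=k_0<k_1<\dots<k_r$. Such pairs have degree $\sum c_i\binom{k_i}2$ and
form the space $\prod_i\operatorname{Sym}^{c_i}(S^1)$. Let $d_i$ be the product
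of the $c_i$ points in the $i$th factor, and put $\tau_i=d_id_{i+1}\cdots d_r$.
The fibres of the map $(\tau_i)$ to $(S^1)^r$ are products of simplices. Their
barycentres show that it is a homotopy equivalence on the fixed set of every
finite group of rotations and inversions.

Put $\lambda_i=c_i+\dots+c_r$ and $m_i=k_i-k_{i-1}$. Then
$\det s=\prod\tau_i^{m_i}$, and multiplying $s$ by $\xi$ multiplies $\tau_i$ by
$\xi^{\lambda_i}$. These are precisely the rules for the linear characters
$\prod\tau_i\circ\det$ of $\prod\GL_{m_i}^\epsilon(q)$. This group is
$\wt R_e$ for $e$ of Jordan type $(\lambda_i^{m_i})$, and
$\deg e=\sum c_i\binom{k_i}2$.

A subgroup of $\Lambda\rtimes\cA$, together with $F$, is generated by a finite
group $K$ and one map $\Phi$ as in Lemma~\ref{lef}. Applying that lemma to both
spaces, with $\det s$ fixed, shows that the counts agree.
\end{proof}

\subsection{Symbols}
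For a finitely supported integer sequence $\mu$ put
$t^\mu=u^{\sum\mu_i}v^{\sum(i-1)\mu_i}$, and let $t_k=u^kv^{k(k-1)/2}$.

Arrange the entries of a symbol in decreasing order. After shifting, they form
an infinite sequence $\alpha=\alpha^0+\mu$ in which no value occurs three
times. Here $\alpha^0=(0,0,-1,-1,\dots)$ for symbols of even defect, and
$\alpha^0=(0,-1,-1,-2,-2,\dots)$ for odd defect. The exponents of $u$ and $v$
in $t^\mu$ are the rank and the $a$-value \cite[Chapter 4]{L84}.

Let $\Sigma_0$ and $\Sigma_1$ be the sums of $2^{j}t^\mu$ in these two cases,
where $j$ is the number of values occurring once. Let
$\Sigma_\emptyset=\prod_{k\text{ even}}(1-t_k)^{-1}$ be the part of $\Sigma_0$
with $j=0$. Then $\frac12\Sigma_1$ enumerates the symbols of odd defect, and
$\Sigma_\emptyset$ enumerates the degenerate symbols, including the empty one.
The non-degenerate symbols of even defect and given type $\pm$ are enumerated
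by $\frac14(\Sigma_0-\Sigma_\emptyset)$. A superscript $(2)$ means that $u$ and
$v$ are squared. Put
\[
\Pi_\pm=\prod_k(1\pm t_k),\qquad
\Delta(c)=\Sigma_\emptyset\prod_{k\text{ odd}}(1+ct_k).
\]
For $X\in\{B,C,D\}$, let $\langle c_1,c_2,c_3,c_4\rangle_X$ be the sum of
$u^{\mathrm{rank}}v^{\deg e}\prod c_m$ over the Jordan types of nilpotent
elements in type $X$. The product is over the non-zero multiplicities $m$ of
the odd parts (the even parts in type $C$), and $c_{m+2}=c_m$ for $m\geq3$.

\begin{lemma}\label{symbols}
\begin{itemize}
\item[(a)] $\langle4,7,8,8\rangle_X$ equals $\Sigma_1^2\Pi_-$,
$\frac12\Sigma_0\Sigma_1\Pi_-$, $\Sigma_0^2\Pi_-$ for $X=B,C,D$.
\item[(b)] $\langle0,3,0,4\rangle_X$ equals
$\frac12\Sigma_1\Sigma_\emptyset\Pi_-$, $\Sigma_0\Sigma_\emptyset\Pi_-$ for
$X=C,D$.
\item[(c)] $\langle2,1,0,0\rangle_X$ equals $\Sigma_1^{(2)}\Pi_+$,
$\Sigma_0^{(2)}\Pi_+$ for $X=B,D$.
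\item[(d)] $\langle0,c,0,0\rangle_D=\Delta(c)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[\S11]{L84b} and \cite[\S13.3]{Car}, the Jordan types correspond to the
sequences $\beta=\beta^0+\mu$ with $\beta_i\geq\beta_{i+1}$ and
$\beta_i\geq\beta_{i+2}+2$. Here $\beta^0$ is the sum of the two sequences
$\alpha^0$ occurring in (a), and $t^\mu=u^{\mathrm{rank}}v^{\deg e}$. The
multiplicities $m$ are the lengths of the finite maximal runs of consecutive
integers occurring once in $\beta$. In type $C$ there is also an infinite run.

Call the difference of the $k$th and $(k+1)$st entries the $k$th gap. In (a) we
add two sequences $\alpha,\alpha'$, and $\Pi_-$ may add $1$ to a gap at the cost
of a sign. Prescribe which gaps of $\alpha$ and $\alpha'$ vanish. The
generating function for the $k$th gap of the sum $\beta$ is then $1-t_k$, $t_k$
or $t_k^2/(1-t_k)$, according as both, one or none of the two $k$th gaps
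vanish. Adjacent gaps cannot vanish in the same sequence. So $\beta$ is as
above, a repeated entry has weight $1$, and a run of length $1$ has weight $4$.
In a longer run the vanishing gaps alternate between $\alpha$ and $\alpha'$.
This can happen in two ways, each of weight $4$. For length $2$ both gaps may
also vanish, with weight $-1$. An infinite run has a forced pattern, of weight
$2$. This proves (a).

In (b) the vanishing gaps of $\alpha'$ are exactly the odd ones. So all finite
runs have even length, and only one alternating pattern occurs. In (c) a gap of
$\alpha$ vanishes if and only if the gap of $\beta$ is $0$ or $1$. In (d) the
odd gaps are $0$ or $1$, and the even gaps are at least $2$.
\end{proof}

\subsection{Spin and symplectic groups}

\begin{proposition}\label{spin}
Equation \eqref{goal} holds if $G=\Spin(V)$ and $a,b$ are induced by $\Or(V)$.
It also holds if $G$ is symplectic and $a,b$ are inner.
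\end{proposition}

\begin{proof}
Let $G=\Spin(V)$ and $G'=\GSpin(V)$. Let $\eta$ be the quadratic character of
$\F_q^\times$ and $\theta$ the spinor character of $G'$. Let $\omega$ be a
character of the scalars $\F_q^\times$, either trivial or with $\omega(-1)=-1$.
Write $\cG',\cL'$ for the sets of bundles for $G'$ over $\omega$, using only
cocharacters of $\bG$. Take $\delta\in\SO(V)\setminus\Omega(V)$. If $\dim V=2n$,
let $\sigma$ be a reflection and $\varepsilon$ the type of $V$. A \emph{pair}
means a $\sigma$-orbit of length $2$.

\emph{Step 1. It suffices to compare the fixed sets of $1$, $\theta$, $\sigma$
and $\sigma\theta$ in $\cG'$ and $\cL'$. When $\omega=1$ and $-1\in\Omega(V)$,
this must also be done with the weight $\nu(-1)$.}

The fixed sets of $1$ and $\theta$ determine the counts of $\cG_\nu$ and of its
$\delta$-fixed part. Here we use that, if $|Z(G)|=4$, the two characters $\nu$
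belonging to $\omega\neq1$ are exchanged by $\sigma$. This is all we need when
$\dim V$ is odd.

Let $\dim V$ be even. If $-1\notin\Omega(V)$, then $\delta$ is inner, and the
$\sigma$-fixed count for $G$ is the mean of the counts for $\sigma$ and
$\sigma\theta$. If $-1\in\Omega(V)$, then $\sigma$ and $\sigma\delta$ are
conjugate under a similitude. They fix only bundles with $\omega=1$. Let $D$ be
their common fixed count over $\nu$. Let $D'$ be the count of the bundles fixed
by both, with sign $+$ or $-$ according as they extend to $\Or(V)$ or not. By
Clifford theory, the counts for $\sigma$ and $\sigma\theta$ are $D+D'$ and
$D-D'$. In the non-cyclic case, the side of \eqref{goal} is a combination of the
numbers $D'$ with values of $\nu$ as coefficients. The same applies to $\cL$.

\emph{Step 2. The result for even dimension.}
We claim that both $\cG'$ and $\cL'$ have the following generating functions,
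summed over $n$ and both types of $V$.
\[
\begin{array}{c|l|c|c|c}
&&\text{weight }1&\text{weight }\nu(-1)&\text{weight }\varepsilon\\ \hline
\omega=1&2\,(\sigma\text{-fixed})+\text{pairs}&\Sigma_0^2\Pi_-&
\Sigma_0\Sigma_\emptyset\Pi_-&\Delta(-q)\\
&\text{pairs}&\Delta(-1)&\Delta(-1)&\Delta(-q)\\
&\theta\text{-stable }\sigma\text{-orbits}&\Sigma_0^{(2)}\Pi_+&
\Delta(\eta(2))&\\
&\theta\text{-stable pairs}&\Delta(1)&\Delta(\eta(2))&\\ \hline
\omega\neq1&\text{all elements}&2\Sigma_0^{(2)}\Pi_+&&2\Delta(-q)\\
&\text{fixed by }\theta\text{ or }\sigma\theta&2\Sigma_0^{(2)}\Pi_+&&
2\Delta(-\eta(-1))
\end{array}
\]
We also claim that $\theta$ acts as $\sigma^n$ on the pairs in the fourth row.

These data suffice. For $\omega=1$, only the type with $-1\in\Omega(V)$
contributes to the third and fourth rows and to the middle column. For
$\omega\neq1$, the reflection negates the central elements above $-1$. So
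$\sigma$ has no fixed points, and the type of $V$ decides which of $\theta$ and
$\sigma\theta$ can have any.

\emph{Step 3. The set $\cG'$.}
We use the parametrization of characters of classical groups in
\cite{L77,L88,AMR}. The characters over $\omega$ lie in the series of
similitudes $s$ with a fixed multiplier $m$. It is $1$ if $\omega=1$ and a
non-square otherwise. Each pair of eigenvalues $\xi\neq m/\xi$ carries a
partition. Let $f_k\in\F_q[X]$ be the monic polynomial having the root
$\xi+m/\xi$ once for each column of length $k$. It is an arbitrary monic
polynomial prime to $X^2-4m$, and contributes $t_k^{\deg f_k}$. The eigenvalues
$\pm\sqrt m$ carry two symbols $\Lambda_\pm$ if $m=1$, and one symbol over
$\F_{q^2}$ otherwise. We call these data a \emph{label}.

If all its symbols are degenerate, a label belongs to a pair of characters.
Otherwise, for $m=1$, it belongs to as many characters as it has non-degenerate
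symbols, and they are fixed by $\sigma$. For $m\neq1$ it belongs to four
characters, two in each of two rational series. Multiplication by $\theta$
replaces $s$ by $-s$. Call a label \emph{symmetric} if it is unchanged by this.

For a symmetric degenerate label with $m=1$, an isometry carrying the data for
$s$ to those for $-s$ has determinant $(-1)^n$. So $\theta$ acts as $\sigma^n$.
For a symmetric non-degenerate label, the triple $(s,x,\rho)$ of
Section~\ref{lefschetz} is fixed by all of $C$. So the diagonal automorphisms
permute the bundles below it regularly. If $-1\in\Omega(V)$, then $\delta$ moves
them, and the bundles for $G'$ are $\theta$-fixed. If $-1\notin\Omega(V)$, they
form a $\sigma$-stable orbit of length $2$. Then $\sigma$ fixes both, by
\cite[Theorem A]{S25} applied to the spin factor of $L_x$. Hence the rows
involving $\theta$ count exactly the bundles with symmetric labels.

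Modulo $\Or(V)$, the cocharacters with centralizer
$\GL_{n_1}\times\dots\times\GL_{n_j}\times\GSpin(V')$ form an open $j$-cell. So
we must divide the series for the $f_k$ by the corresponding series for the
general linear groups. The latter is a sum over monic polynomials prime to $X$.

The weights $\nu(-1)$ and $\varepsilon$ involve $f_k$ only for odd $k$. They do
so through $\eta(\prod(2+X))$ and $\eta(\prod(X^2-4m))$, the products being over
the roots of $f_k$. On the general linear factors they are $\eta(\det s)$ and
$1$. A symmetric $f_k$ has the form $X^cg(X^2)$ with $c\in\{0,1\}$. The
resulting series in $t=t_k$ are elementary $L$-functions:
\[
\begin{array}{l|c|c|c}
&f_k&\GL&\text{quotient}\\ \hline
m=1&\frac{(1-t)^2}{1-qt}&\frac{1-t}{1-qt}&1-t\\[3pt]
m=1,\ \text{weight }\nu(-1)&1-t&1&1-t\\[3pt]
m\neq1&\frac{1-t^2}{1-qt}&\frac{1-t}{1-qt}&1+t\\[3pt]
\text{weight }\varepsilon&1-t&\frac{1-t}{1-qt}&1-qt\\[3pt]
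\text{symmetric}&(1+t)\frac{1-t^2}{1-qt^2}&\frac{1-t^2}{1-qt^2}&1+t
\end{array}
\]
In the last row the weighted sums over $g$ cancel in the same way. The factor
$X^c$ leaves $1+\eta(2)t$ for the weight $\nu(-1)$, and $1+\eta(-m)t$ for the
weight $\varepsilon$.

Degenerate symbols have weight $1$. Changing the type of a non-degenerate symbol
changes $\varepsilon$, and for $\Lambda_-$ it also changes $\nu(-1)$. So these
symbols cancel in the corresponding weighted sums. Multiplying the quotients by
the series for the symbols gives the table of Step 2.

\emph{Step 4. The set $\cL'$.}
The centralizer of a triple in $\Or(V)$ is a product of symplectic groups, which
play no role, and of groups $\Or(M_i)$ for the odd parts $i$. As $e$ and $V$
vary, each $M_i$ runs independently over its two isometry classes. Let
$m=\dim M_i$ from now on.

Let $\omega=1$. The first row counts bundles for $\Or(V)$, and the second counts
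those fixed by $\det$. For $m=1$ each form has $2$ characters $\tau$, and for
$m\geq3$ it has $4$; all are linear. Their total with weight $\nu(-1)$ is $0$ for
odd $m$ and $4$ for even $m$. For $m=2$ each form has $4$ linear characters, of
total weight $4$. The $\det$-fixed bundles count $\frac{q-3}2-(q-1)$ for
$\Or_2^+$ and $\frac{q-1}2$ for $\Or_2^-$. With the three weights, their totals
are $-1$, $-1$ and $-q$. So the first row is $\langle4,7,8,8\rangle$,
$\langle0,3,0,4\rangle$, $\langle0,-q,0,0\rangle$. The second is
$\langle0,c,0,0\rangle$ with $c=-1,-1,-q$.

A factor with $m\geq3$ excludes $\theta$-stable orbits. It also excludes
$\omega\neq1$, as $\Spin(M_i)$ contains the scalar $-1$. So in the other rows all
$m\leq2$. Let $k$ be the number of factors with $m=1$.

In the third and fourth rows, each $\Or_2$ must carry the character induced from
a character of order $4$. This exists for exactly one form, and has
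$\nu(-1)=\eta(2)$. If $k>0$, the restriction of $\theta$ to $\Or_1^k$ must be $1$
or $\det$. This leaves two choices of forms, with $2^{k-1}$ characters each,
whose total with weight $\nu(-1)$ is $0$. If $k=0$ we obtain one pair. On it,
$\theta$ acts as a reflection in each $\Or_2$, hence as $\sigma^n$.

Let $\omega\neq1$. Here $\GSpin_2$ is the unit group of $\F_q[X]/(X^2-d)$, and the
reflection acts freely on its bundles over $\omega$. The orbits count
$\frac{1-q}2$ for the split form and $\frac{1+q}2$ for the other. A
$\theta$-stable orbit exists if and only if $\eta(-d)=-1$, and it is then unique.
Given an orbit for each $\Or_2$, the bundles above it correspond to the simple
modules of the even Clifford algebra on $k$ generators. There is one if $k$ is
odd, and a pair if $k$ is even. For $k=0$ there is again a pair.

Lemma~\ref{symbols} now gives the table of Step 2.

\emph{Step 5. Types $B$ and $C$.}
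For odd $\dim V$ the symbols have odd defect and each label belongs to one
character. Steps 3 and 4 give $\frac14\Sigma_1^2\Pi_-$ and
$\frac14\langle4,7,8,8\rangle_B$ for the full sets with $\omega=1$. They give
$\frac12\Sigma_1^{(2)}\Pi_+$ and $\frac12\langle2,1,0,0\rangle_B$ for each of the
three other counts.

For symplectic groups, $\Lambda_+$ has odd defect and $\Lambda_-$ has even
defect. A label belongs to one character if $\Lambda_-$ is degenerate, and to two
otherwise. With the weights $1$ and $\nu(-1)$, the set $\cG$ gives
$\frac12\Sigma_1\Sigma_0\Pi_-$ and $\frac12\Sigma_1\Sigma_\emptyset\Pi_-$. The set
$\cL$ gives $\langle4,7,8,8\rangle_C$ and $\langle0,3,0,4\rangle_C$. In all cases
Lemma~\ref{symbols} applies.
\end{proof}

\section{Exceptional groups and triality}\label{exceptional}

In the remaining cases $\langle a,b\rangle$ has cyclic image in $\Out(G)$. So we
only have to compare fixed counts. We write polynomials by listing their
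exponents; thus $[3^2,7]$ means $2v^3+v^7$.

\subsection{Layers}
For a root system $\Psi$, let $\su(\Psi)=\sum_\rho v^{a(\rho)}$, summed over the
unipotent characters of the split group. Define $\se(\Psi)$ recursively by
$\su(\Psi)=\sum\se(\Psi')$, where $\Psi'$ runs over the classes of Levi
subsystems. Then $\se$ is multiplicative, and $\se(A_n)=v^{n(n+1)/2}$. The lists
in \cite[\S13.8, \S13.9]{Car} give
\begin{align*}
\se(B_2)&=[1^2,4],\quad \se(B_3)=\se(C_3)=[4^3,9],\quad
\se(B_4)=[6^3,9^3,16],\\
\se(D_4)&=[3^2,7,12],\quad \se(D_5)=[7^2,13,20],\quad
\se(D_6)=[10^3,13^2,16,21,30],\\
\se(D_8)&=[13^2,18^3,21^3,24^3,29,31^2,34,43,56],\\
\se(E_6)&=[7^3,15^3,25,36],\quad
\se(E_7)=[11^3,16^6,22,25^3,30^3,37,46,63].
\end{align*}
In type $D$ these are also the coefficients of
$\frac14(\Sigma_0+3\Sigma_\emptyset)\Pi_-$.

A \emph{layer} $X\subseteq T$ is a connected component of an intersection of
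kernels of roots. Its type is the system of roots trivial on it, and $W_X$ is
its stabilizer in $W$. The layers through $1$ correspond to the Levi subsystems.
All classes of layers can be read from the faces of the alcove; compare
\cite{So}.

\begin{lemma}\label{layers}
Let $\bG$ be exceptional or of type $D_4$. Let $K$ be a subgroup of $C^F$ or, if
$\nu=1$, a group of graph automorphisms commuting with $F$. Then
\[
[\wt{\cG}_{\wt\nu}^K]=\sum_X\se(X)\,\Lef(\gamma F,(X/W_X)^K),
\]
where $X$ runs over the classes of layers stable under $K$ and $\gamma F$.
\end{lemma}

\begin{proof}
The layers to which $(s,x)$ is tangent correspond to the Levi subsystems of its
root system $\Psi$. We claim that $\su(\Psi)=\sum\se(\Psi')$ stays true if we
keep only the characters and the classes fixed by a group of diagram
automorphisms. In type $A$ both are indexed by partitions. At most one component
of $\Psi$ is of another type. If anything is moved in that component, it has
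type $D$. The moved characters then match the moved classes of Levi subsystems,
all of type $A$, with the same degrees. This proves the claim. Now apply
Lemma~\ref{lef}.
\end{proof}

Lift $X$ to an affine space, and divide by the reflections in its stabilizer in
the affine Weyl group. The quotient is the product of a convex polytope and a
Euclidean space, and the polytope retracts equivariantly to its barycentre.
Apply Howlett's tables \cite{Ho} to the root system of a vertex lying on $X$.
They show that $X/W_X$ retracts in this way to a point or an interval, with the
following exceptions:
\begin{itemize}
\item for $A_2$ in $D_4$, and for $A_4+A_1$ in $E_7$, it is the sphere
$(S^1)^2/\pm1$;
\item in $E_6$ it retracts to a circle for the types $2A_1$, $A_2+A_1$,
$A_2+2A_1$, $A_3$, $A_3+A_1$, $A_3+2A_1$, $A_4$, $A_4+A_1$ and $D_5$.
\end{itemize}
For all other layers the Lefschetz number in Lemma~\ref{layers} is $1$.

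\subsection{Nilpotent orbits}
Let $A$ be the component group of $\bR_e$. We may choose $e$ so that $F$ acts
trivially on $A$, apart from its action on the image of $Z(\bG)$; see \cite{Ta}.
For $c\in A$, let $B_c$ be the quotient of $(\bR_e^\circ)^{cF}$ by the subgroup
generated by its $p$-elements. Let $Y$ be the space of all real cocharacters of
$Z(\bR_e^\circ)$ over $\overline{\F}_q$. Whenever some $B_c$ is non-trivial,
$A$ has cyclic Sylow subgroups, so characters of $B_c$ extend to their
stabilizers. If $F$ is trivial on $A$, the orbit therefore contributes to
$[\cL]$ the term $v^{\deg e}$ times
\begin{equation}\label{triples}
\frac1{|A|}\sum_{a,b,c}(-1)^{\dim Y^{a,b,cF}}\,|\Irr(B_c)^{a,b}|,
\end{equation}
summed over the commuting triples in $A$.

We record the structure of $\bR_e$, taken from \cite{Al,LT}, by a \emph{shape}.
The shapes $1,S_2,S_3,S_4,S_5$ mean that $\bR_e^\circ$ is simply connected and
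semisimple, with this component group. For them \eqref{triples} is
$1,4,8,21,39$. The shape $\pi$ means connected and semisimple with fundamental
group of order $2$, and gives $2$. The group $\PGL_3.2$ gives $5$. The shape
$T_j.A$ means that the derived group of $\bR_e^\circ$ is simply connected with
quotient a torus of rank $j$. The shape $T_1.2$ gives $7$. Orbits are listed
below by their degrees.

\subsection{Types $G_2$, $F_4$ and $E_8$}
The layers through $1$ contribute
\begin{align*}
\su(G_2)={}&[0,1^8,6],\qquad
\su(F_4)=[0,1^4,2,3^2,4^{21},9^2,10,13^4,24],\\
\su(E_8)={}&[0,1,2,3^4,4^4,5,6^5,7^8,8^8,9,10^8,11^4,12^5,13^5,14^2,15^5,\\
&\ 16^{39},20,21^5,22^2,23,24^4,25^4,26^4,28^4,30^4,31,32^8,36,37^8,\\
&\ 42^4,46,47,52^4,63^4,74,91,120].
\end{align*}
The other layers in $G_2$ have types $2A_1$ and $A_2$, and contribute $[2,3]$.
In $F_4$ they have types $2A_1$, $3A_1$, $2A_2$, $A_3$, $A_3+A_1$, $B_2+A_1$,
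$C_3+A_1$, $B_4$, and contribute $[2^3,3,5^4,6^5,7,9^3,10,16]$. In $E_8$ they
have types $4A_1$, $5A_1$, $A_2+4A_1$, $3A_2$, $3A_2+A_1$, $A_3+2A_1$,
$A_3+3A_1$, $A_3+A_2+2A_1$, $2A_3$, $2A_3+A_1$, $2A_4$, $A_5+A_1$, $A_5+2A_1$,
$A_5+A_2$, $A_5+A_2+A_1$, $A_7$, $A_7+A_1$, $A_8$, $D_4+2A_1$, $D_4+A_3$,
$D_5+2A_1$, $D_5+A_3$, $D_6+A_1$, $D_8$, $E_6+A_2$, $E_7+A_1$, and contribute
\begin{align*}
&[4,5^3,7,8,9^7,10^4,11^4,12^4,13^6,14^3,15,16,17^8,18^8,19^2,20,21^3,\\
&\ 22^2,23,24^3,26^4,28^2,29^2,31^6,34,36,38,39,43,47,56,64].
\end{align*}
The nilpotent orbits are as follows.
\[
\begin{array}{c|c|l|l|l}
\text{shape}&\eqref{triples}&G_2&F_4&E_8\\ \hline
1&1&0,2,3,6&0,3,6,7,&0,1,2,4,6,7,8,9,11,12^2,14,16,\\
&&&9,16,24&19^2,20^2,22^2,26,28,34,36^2,38,\\
&&&&39,43,46,56,64,74,91,120\\
\pi&2&&3,10&15,22,23,29,47\\
S_2&4&&1,2,5,6,&3,4,5,6,10,13,14,15,18^2,21^2,\\
&&&9,13&25,30,42,52,63\\
\PGL_3.2&5&&&28\\
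T_1.2&7&&&9,11,12,13,24,26,31\\
S_3&8&1&&7,8,10,17,32,37\\
S_4&21&&4&\\
S_5&39&&&16
\end{array}
\]
Comparing coefficients gives $[\cG]=[\cL]$. A field automorphism $F_0$ of
$G_2(q)$ fixes $\cL$ pointwise. Its fixed count on $\cG$ is given by
Lemma~\ref{layers} with $F_0$ in place of $F$, so it is also unchanged.

\subsection{Type $E_7$}
Here $[\cG_\nu]=\frac12[\wt{\cG}_{\wt\nu}]+\frac32[\wt{\cG}_{\wt\nu}^C]$, and $F$
fixes every class of layers. There is one pair of classes exchanged by $C$ for
each of the twelve Levi types containing $(3A_1)''$, and for each of $A_3+3A_1$,
$A_5+A_2$, $D_6+A_1$. The $C$-stable classes are those of the other Levi types
and of the non-Levi types $4A_1$, $5A_1$, $3A_2$, $A_3+2A_1$, $2A_3$,
$2A_3+A_1$, $A_5+A_1$, $A_7$, $D_4+2A_1$. Let $\sP$ be the sum of $\se(X)$ over
the stable classes other than $A_4+A_1$, and $\sQ$ the sum over the pairs. Then
\begin{align*}
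\sP={}&[0,1,2,3^4,4^2,5^4,6^2,7^8,8,9^3,10,12^2,13^3,14,15^4,\\
&\ 16,20,21,25,28,36],\\
\sQ={}&[3,4^3,6,7,8^4,9,10^4,11^6,13^3,14^3,15,16^8,17,18,21^2,22^2,\\
&\ 25^3,30^4,31,37,46,63].
\end{align*}
On the sphere, $\gamma F$ has Lefschetz number $1+q^2$. The group $C$ has two
fixed points there, both fixed by $F$. Hence
\[
[\cG_\nu]=2\sP+\tfrac12(q^2+7)v^{11}+\delta_{\nu,1}\sQ .
\]
The orbits fall into three families.
\begin{itemize}
\item $\bR_e=Z(\bG)\times\bR'$. The shape of $\bR'$ is $1$ in degrees
$0$, $1$, $2$, $4$, $6^2$, $8$, $9$, $12^2$, $16$, $20$, $21$, $28$, $36$. It is
$\pi$ in degrees $9,13$, it is $S_2$ in degrees $3,5,15$, and it is $S_3$ in
degree $7$. Each $\nu$ receives twice the number attached to the shape.
\item $\bR_e^\circ$ is semisimple and contains $Z(\bG)$. The shape is $1$ in
degrees $3$, $6$, $7$, $9$, $10$, $15$, $17$, $18$, $21^2$, $31$, $37$, $46$,
$63$. It is $\pi$ in degree $22$, it is $S_2$ in degrees $8,30$, and it is $S_3$
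in degree $16$. Only $\nu=1$ occurs.
\item The shape is $T_1.2$ in degrees $4,10,13,14,25$, and $T_2.2$ in degree
$11$. The component group inverts the torus, and $Z(\bG)$ embeds in it. For
$T_1.2$, formula \eqref{triples} splits into $5$ for $\nu=1$ and $2$ for
$\nu\neq1$. For $T_2.2$ it splits into $\frac12(q^2+7)+6$ and $\frac12(q^2+7)$.
\end{itemize}
The sum of these terms is $[\cG_\nu]$.

\subsection{Type $E_6$}
Let $\epsilon=1$ in the split case and $\epsilon=-1$ otherwise. On $T/W$, the map
$F$ is the $\epsilon q$th power and the graph automorphism $\sigma$ is inversion.

The contractible $C$-stable layers have types $\emptyset$, $A_1$, $3A_1$, $4A_1$,
$A_2$, $3A_2$, $D_4$. The types $2A_2$, $2A_2+A_1$, $A_5$, $A_5+A_1$, $E_6$ each
give three classes, on which $C$, $F$ and $\sigma$ act as they do on $C$. The
sums of $\se$ over these two lists and over the circles are
\begin{gather*}
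\sP=[0,1,3^4,4,7,9,12],\qquad \sQ=[6,7^4,15^4,16,25,36],\\
\sR=[2,4,5,6,7^3,8,10,11,13,20].
\end{gather*}
At a $C$-fixed point of the alcove, only the types in the first list occur as
stable Levi classes. So $C$ has no fixed point on a circle. The map $\sigma$ has
two, and both are fixed by $F$. Since $\sigma$ inverts $C$, the $\sigma$-fixed
points of $\cG$ correspond bijectively to those of $\wt{\cG}_1$. Thus
\begin{align*}
[\cG_\nu]&=3\sP+\tfrac13(1-\epsilon q)\sR+\delta_{\nu,1}\sQ
&&\text{if }3\mid q-\epsilon,\\
[\cG]&=\sP+(1-\epsilon q)\sR+\sQ&&\text{if }3\nmid q-\epsilon,\\
[\cG^\sigma]&=\sP+2\sR+\sQ .
\end{align*}
Outside degree $7$, the three polynomials match three families of orbits.
\begin{itemize}
\item For $\sP$: $\bR_e=Z(\bG)\times\bR'$, with $\bR'$ of shape $1$ in degrees
$0,1,4,9,12$ and $S_2$ in degree $3$.
\item For $\sQ$: $\bR_e^\circ$ contains $Z(\bG)$, with shape $1$ in degrees
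$6,16,25,36$ and $S_2$ in degree $15$.
\item For $\sR$: the shape is $T_1$ in degrees $2,4,5,6,8,10,11,13,20$. The
centre embeds in the torus, which has $q-\epsilon$ points and is inverted by
$\sigma$.
\end{itemize}
The two orbits of shape $S_2$ meet the Lie algebra of $\bG^\sigma=F_4$. So each
has four $\sigma$-fixed bundles.

The only orbit of degree $7$ is $D_4(a_1)$. Here $\bR_e=T_2\rtimes S_3$, where
$T_2\supseteq Z(\bG)$ is the maximal torus of $\SL_3$ with its usual action. We
take $e$ in the orbit $F_4(a_3)$ of $F_4$. Then $\sigma$ inverts $T_2$ and
centralizes $S_3$. Sort \eqref{triples} according as $\langle a,b\rangle$ has
order $1$, $2$ or $3$. This gives $1+3(1-\epsilon q)+4|Z(G)|$. If $|Z(G)|=3$,
each $\nu\neq1$ receives $\frac13+(1-\epsilon q)+\frac83$. The $\sigma$-fixed
count is \eqref{triples} with $a\sigma$ in place of $a$. Sorted by the order of
$a$, it is $5+3+3=11$. These are the coefficients of $v^7$ above.

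\subsection{Triality}
By Proposition~\ref{spin}, it remains to treat the full sets for ${}^3D_4(q)$,
and the fixed sets of a triality $\tau$ for $D_4(q)$ and ${}^3D_4(q)$. As $\tau$
fixes no non-trivial element of $C$, these counts are the same for $\cG$ and
$\wt{\cG}_1$.

The contractible $\tau$-stable layers have types $\emptyset$, $A_1$, $3A_1$,
$4A_1$, $D_4$, and contribute $[0,1,3^3,4,7,12]$. The sphere contributes
$(1+q^2)v^3$ to the full count and $2v^3$ to the $\tau$-fixed count.

The $\tau$-stable orbits have degrees $0,1,3,4,7,12$. Outside degree $3$ the
group $\bR_e^\circ$ is simply connected and semisimple, and $A$ is trivial or
$Z(\bG)$. So each of these orbits contributes $1$. In degree $3$ we have
$\bR_e=T_2.2$. For ${}^3D_4(q)$ the two forms of the torus have orders
$q^2\pm q+1$, and \eqref{triples} is $q^2+4$. The $\tau$-fixed bundles are the
four that are trivial on the torus, and one induced from a character of order
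$3$. So the counts agree.

This completes the proof of \eqref{goal}, and hence of Theorem~\ref{count}.

\section{Dade's conjecture}\label{proof}

\subsection{The induction}
For admissible $\bH$ and $z\in Z(\bH)^F$, put
\[
D_z(H)=\int_H\ \sum_{\chi\in\Irr(P_x)}\frac{\chi(z)}{\chi(1)}\,v^{\deg\chi}.
\]
Each $P_x$ contains a Sylow $p$-subgroup of $H$. So $\deg\chi$ determines the
defect of $\chi$, and defect zero corresponds to degree $N(H)$.

\begin{proposition}\label{induction}
The polynomial $D_z(H)$ is a scalar multiple of $v^{N(H)}$.
\end{proposition}

\begin{proof}
Let $c_z(H)$ be the coefficient of $v^{N(H)}$. The group $P_x$ has characters of
defect zero only if $x$ is central in $\bH^\circ$. They are then the characters
above the Steinberg character of $S$. This extends to $P_x$, with $z$ acting
trivially, through the action on the homology of the building. By Gallagher's
theorem they correspond to the characters of $P_x$ trivial on $p$-elements.
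Applying this to each $R_e$ gives
\[
[\cL(H)]_z=\sum_ev^{\deg e}\,c_z(R_e).
\]
In Theorem~\ref{formula} the functions $n^s$ are linearly independent. So we may
replace $n^s$ by $v^{N(H)-\log_qn_p}$, which gives
\[
[\cG(H)]_z=\sum_ev^{\deg e-N(R_e)}\,D_z(R_e).
\]
The left sides agree by Theorem~\ref{count}. By Lemma~\ref{closed} and induction
on $\dim\bH$, the terms with $e\neq0$ agree. Hence so do the terms with $e=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The blocks of positive defect of $G$ are indexed by the characters
$\nu\in\Irr(Z(G))$ \cite{Hu}. By the Borel--Tits theorem and the reductions in
\cite{KR}, Dade's sum for the block of $\nu$ and a defect $d>0$ equals
\[
\int_G\bigl|\{\chi\in\Irr(P_x\mid\nu):\chi\text{ has defect }d\}\bigr| .
\]
For $d=0$ all terms of Dade's sum are zero. The group $\bG$ is admissible.
Proposition~\ref{induction} and Fourier inversion on $Z(G)$ show that the
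integral vanishes. \hfill$\square$

\medskip
Since $Z(G)$ is a $p'$-group, the blocks of a central quotient of $G$ are blocks
of $G$, with the same sums. Corollary~\ref{cor} follows, as $h=12,12,18,30$ in
types $F_4,E_6,E_7,E_8$.

\begin{remark}
Two questions are left open.
\begin{enumerate}
\item[(a)] We prove nothing for $p\leq3(h-1)$. The bound is needed for the
Jacobson--Morozov theory, and it covers the weaker bounds used for Serre's
theorem and the orbit method.
\item[(b)] We do not verify the inductive condition of \cite{S17}, which involves
all automorphisms. For extensions of $p'$-index by algebraic automorphisms,
Theorem~\ref{formula} already applies. There the numerical statement would follow
from \eqref{goal} for the pairs $(a,b)$ that we have not treated.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} A. V. Alekseevski, \emph{Component groups of the centralizers of
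unipotent elements in semisimple algebraic groups}, Amer. Math. Soc. Transl.
Ser. 2, vol. 213, 2005.

\bibitem{AHH} J. An, F. Himstedt, S.-C. Huang, \emph{Uno's invariant conjecture
for Steinberg's triality groups in defining characteristic}, J. Algebra 316
(2007).

\bibitem{AMR} A.-M. Aubert, J. Michel, R. Rouquier, \emph{Correspondance de Howe
pour les groupes r\'eductifs sur les corps finis}, Duke Math. J. 83 (1996).

\bibitem{BMR} M. Bate, B. Martin, G. R\"ohrle, \emph{A geometric approach to
complete reducibility}, Invent. Math. 161 (2005).

\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle, R. Tange, \emph{Closed orbits and
uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc.
365 (2013).

\bibitem{Bird} K. Bird, \emph{Dade's ordinary conjecture for the finite special
unitary groups}, Parts I--III, preprints.

\bibitem{BSV} T. Bozec, O. Schiffmann, E. Vasserot, \emph{On the number of points
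of nilpotent quiver varieties over finite fields}, Ann. Sci. \'Ec. Norm. Sup\'er.
53 (2020).

\bibitem{Bra} T. Braden, \emph{Hyperbolic localization of intersection
cohomology}, Transform. Groups 8 (2003).

\bibitem{BH} O. Brunat, F. Himstedt, \emph{On equivariant bijections relative to
the defining characteristic}, J. Algebra 334 (2011).

\bibitem{CS13} M. Cabanes, B. Sp\"ath, \emph{Equivariance and extendibility in
finite reductive groups with connected center}, Math. Z. 275 (2013).

\bibitem{CS17} M. Cabanes, B. Sp\"ath, \emph{Equivariant character
correspondences and inductive McKay condition for type $A$}, J. Reine Angew.
Math. 728 (2017).

\bibitem{CS26} M. Cabanes, B. Sp\"ath, \emph{The McKay conjecture on character
degrees}, Ann. of Math. 203 (2026).

\bibitem{Car} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes
and complex characters}, Wiley, 1985.

\bibitem{Dade} E. C. Dade, \emph{Counting characters in blocks I}, Invent. Math.
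109 (1992).

\bibitem{Dav} B. Davison, \emph{The critical CoHA of a quiver with potential},
Q. J. Math. 68 (2017).

\bibitem{Ge} P. G\'erardin, \emph{Weil representations associated to finite
fields}, J. Algebra 46 (1977).

\bibitem{He} S. Herpel, \emph{On the smoothness of centralizers in reductive
groups}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Ho} R. B. Howlett, \emph{Normalizers of parabolic subgroups of
reflection groups}, J. London Math. Soc. 21 (1980).

\bibitem{Hu} J. E. Humphreys, \emph{Defect groups for finite groups of Lie type},
Math. Z. 119 (1971).

\bibitem{Kaw} N. Kawanaka, \emph{Generalized Gelfand--Graev representations and
Ennola duality}, Adv. Stud. Pure Math. 6 (1985).

\bibitem{Kaz} D. Kazhdan, \emph{Proof of Springer's hypothesis}, Israel J. Math.
28 (1977).

\bibitem{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108
(1978).

\bibitem{KR} R. Kn\"orr, G. R. Robinson, \emph{Some remarks on a conjecture of
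Alperin}, J. London Math. Soc. 39 (1989).

\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Cohomological Hall algebra,
exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun.
Number Theory Phys. 5 (2011).

\bibitem{Ku} C. Ku, \emph{Dade's ordinary conjecture for the finite unitary
groups in the defining characteristic}, Ph.D. thesis, Caltech, 1999.

\bibitem{LT} R. Lawther, D. M. Testerman, \emph{Centres of centralizers of
unipotent elements in simple algebraic groups}, Mem. Amer. Math. Soc. 210 (2011).

\bibitem{L77} G. Lusztig, \emph{Irreducible representations of finite classical
groups}, Invent. Math. 43 (1977).

\bibitem{L84} G. Lusztig, \emph{Characters of reductive groups over a finite
field}, Ann. of Math. Stud. 107, 1984.

\bibitem{L84b} G. Lusztig, \emph{Intersection cohomology complexes on a reductive
group}, Invent. Math. 75 (1984).

\bibitem{L88} G. Lusztig, \emph{On the representations of reductive groups with
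disconnected centre}, Ast\'erisque 168 (1988).

\bibitem{McN} G. J. McNinch, \emph{The centralizer of a nilpotent section},
Nagoya Math. J. 190 (2008).

\bibitem{OU} J. B. Olsson, K. Uno, \emph{Dade's conjecture for general linear
groups in the defining characteristic}, Proc. London Math. Soc. 72 (1996).

\bibitem{Ri} R. W. Richardson, \emph{On orbits of algebraic groups and Lie
groups}, Bull. Austral. Math. Soc. 25 (1982).

\bibitem{Se} J.-P. Serre, \emph{Compl\`ete r\'eductibilit\'e}, Ast\'erisque 299
(2005).

\bibitem{So} E. Sommers, \emph{A generalization of the Bala--Carter theorem for
nilpotent orbits}, Int. Math. Res. Not. (1998).

\bibitem{S12} B. Sp\"ath, \emph{Inductive McKay condition in defining
characteristic}, Bull. London Math. Soc. 44 (2012).

\bibitem{S17} B. Sp\"ath, \emph{A reduction theorem for Dade's projective
conjecture}, J. Eur. Math. Soc. 19 (2017).

\bibitem{S25} B. Sp\"ath, \emph{Extensions of characters in type D and the
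inductive McKay condition, II}, Invent. Math. (2025); arXiv:2304.07373.

\bibitem{Suk} H. Sukizaki, \emph{Dade's conjecture for special linear groups in
the defining characteristic}, J. Algebra 220 (1999).

\bibitem{Ta} J. Taylor, \emph{On unipotent supports of reductive groups with a
disconnected centre}, J. Algebra 391 (2013).

\bibitem{Tu} V. Turaev, \emph{On certain enumeration problems in two-dimensional
topology}, Math. Res. Lett. 16 (2009).

\end{thebibliography}

\end{document}
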